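\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,mathtools,booktabs}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\hX}{\widehat X}
\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\Lat}{\mathit{Lat}}
\newcommand{\SPT}{\mathit{SPT}}
\newcommand{\MTSpin}{\mathit{MTSpin}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vac}{\mathbf 0}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\DeclareMathOperator{\wall}{wall}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{thmA}{Theorem \ref{point}}
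\newtheorem*{thmB}{Theorem \ref{space}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{data}[equation]{Data}
\newtheorem{ans}[equation]{Ansatz}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title[Crystalline invertible phases on the lattice]{Crystalline invertible phases on the lattice and Borel-equivariant homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Invertible phases with a spatial symmetry are usually computed from an ansatz of Freed-Hopkins and Debray, which identifies them with a Borel-equivariant Borel-Moore homology group. We derive a formula of this form from the definition of phases by finite-depth circuits, with coefficients in a Kitaev spectrum $E$ built from the same circuits. It holds in every dimension, for bosons and fermions, with arbitrary mixing with fermion parity and time reversal. For point groups it is an isomorphism. For crystallographic groups, every class is realized by a periodic state, and two states with the same class lie in the same gapped phase. What remains of the ansatz concerns only $E$. We determine enough of $E$ to confirm the predicted groups of symmetry-protected phases of spinless fermions in dimension two, and to reduce those in dimension three to the classification of two-dimensional phases without symmetry.
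\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

A crystalline invertible phase is a class of gapped states on $\R^d$, without topological order, which are invariant under a group $\Gamma$ that may move the points of space. Groups of such phases have been tabulated by two kinds of reasoning. One assembles states from lower-dimensional blocks \cite{SHFH17,ET19,SXG23}. The other passes to a continuum description, as in the crystalline equivalence principle of Thorngren-Else \cite{TE18}. Freed-Hopkins condensed this picture into one formula, and Debray extended it to symmetries that mix with fermion parity.

\begin{ans}[\cite{FH20,Deb21}]\label{ansatz}
Let $F$ be the spectrum of invertible field theories, so that $F=\Sigma^2I_\Z\MTSpin$ for fermions, with the $\Gamma$-action that records the mixing. Let $V$ be the linear part of the action on $\R^d$. The group of $\Gamma$-symmetric invertible phases is the Borel-equivariant Borel-Moore homology of $\R^d$, namely $\pi_0(S^V\wedge F)^{h\Gamma}$.
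\end{ans}

Debray's fermionic crystalline equivalence principle (FCEP), and the tables computed from it, are theorems about this group. Whether they describe lattice systems depends on two separate claims.
\begin{enumerate}
\item[(a)] Lattice phases with spatial symmetry are given by the formula in Ansatz \ref{ansatz} for \emph{some} spectrum, which does not know how $\Gamma$ acts on space.
\item[(b)] That spectrum is $F$.
\end{enumerate}
Claim (b) is the cobordism conjecture \cite{FH21}. Claim (a) is the crystalline content of the ansatz, and it is disputed. It is false for free fermions, which are classified by genuine equivariant $K$-theory. Sheinbaum and Antol\'in Camarena \cite{SAC26} have argued on these grounds for a non-Borel replacement.

This paper is about (a). We define the group $\Lat^\Gamma(\R^d)$ of invertible lattice states modulo symmetric finite-depth circuits. The sites may be finite-dimensional, as in \cite{CGW10}, or infinite-dimensional, in which case chiral phases are included \cite{JST26}. From the same circuits we build a spectrum $E$ with $\pi_{-k}E=\Lat(\R^k)$, and a homomorphism
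\[
\Phi\colon \Lat^\Gamma(\R^d)\longrightarrow \pi_0(S^V\wedge E)^{h\Gamma}.
\]
The action of $\Gamma$ on $E$ depends only on the extension of $\Gamma$ by fermion parity and on which elements are antiunitary.

\begin{thmA}[Point groups]
If $\Gamma$ is finite, $\Phi$ is an isomorphism.
\end{thmA}

\begin{thmB}[Crystallographic groups]
Suppose a finite-index subgroup of $\Gamma$ acts as a discrete group of translations. Then $\Phi$ is surjective. If $\Phi(\psi)=\Phi(\phi)$, a symmetric circuit takes $\psi\otimes\Omega$ to $\phi\otimes\Omega$, for an ancillary state $\Omega$ which is joined to a trivial product state by a symmetric path of gapped finite-range Hamiltonians.
\end{thmB}

The second theorem covers all space, layer and rod groups, including nonsymmorphic and magnetic ones, together with any finite internal symmetry. It says that $\Phi$ is an invariant of symmetric circuits which determines the symmetric gapped phase. In particular, gapped phases of these states have no invariants beyond the Borel ones.

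The proofs have three steps.
\begin{enumerate}
\item We consider families of circuits whose parameter may drift slowly through space. Excision is then nearly formal, and we obtain $E$ and $\Phi$.
\item We make the parameter into a quantum degree of freedom and superpose its values. This turns a homotopy fixed point into a symmetric state. The Berry phases that arise can be cancelled locally and equivariantly. This settles point groups.
\item Translations by one lattice spacing admit no slowly varying equivariant parameter. We trade them for a large finite quotient of $\Gamma$, using a contractible cone over $\R^d$. We then break that quotient locally, using a uniform superposition of proper graph colorings. This is the state $\Omega$.
\end{enumerate}

We do not prove (b), so we do not prove the FCEP for lattice systems in general. We do compute $E$ in degrees $\ge -1$. As a result, Debray's groups of symmetry-protected phases of spinless fermions are correct on the lattice for $d\le 2$. For $d=3$ they are correct for all point groups if the two-dimensional invertible phases are as expected (Corollary \ref{tables}). We also obtain a lattice form of Lu-Shi-Lu's conjecture on glide symmetry (Corollary \ref{glide}). For infinite $\Gamma$ we do not know whether $\Phi$ is injective. We treat only finite internal symmetry groups.

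\subsection{Reader's guide}
In \S\ref{framework} we define lattice phases, $E$ and $\Phi$. In \S\ref{s_point} we prove the superposition result and Theorem \ref{point}, and in \S\ref{s_space} we prove Theorem \ref{space}. Examples are in \S\ref{examples}, and \S\ref{prior} compares our results and methods with earlier work. Open problems are in \S\ref{outlook}.

\section{Lattice phases on a $\Gamma$-space: the general framework}\label{framework}

\subsection{Invertible states}

\begin{data}\label{thedata}
We fix the following.
\begin{itemize}
\item A discrete group $\tG$ with a central element $(-1)^F$ of order two, with quotient $\Gamma$. For bosons, $\tG=\Gamma$ and all Hilbert spaces are even.
\item A homomorphism $\varepsilon\colon\Gamma\to\{\pm1\}$ marking the antiunitary elements.
\item An isometric action of $\Gamma$ on $\R^d$, with linear part $V$.
\item A normal subgroup $\Lambda\cong\Z^m$ of finite index, $m\ge0$, acting faithfully as a discrete group of translations.
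\end{itemize}
The elements acting trivially on $\R^d$ form the internal symmetry group. We write $\R^d=\R^m\times\R^{d-m}$, where $\R^m$ is spanned by $\Lambda$. The group $\Gamma$ acts on each factor.
\end{data}

A \emph{site} in a metric space $X$ has a position, a separable $\Z/2$-graded Hilbert space, and an even unit vector $\ket0$. Either all sites are finite-dimensional or infinite dimensions are allowed. The reader may fix either convention. A \emph{stock} is a set of sites with uncountably many of each isomorphism type at each point, so \emph{fresh} sites are always available.

When $\Gamma$ acts on $X$, we use a stock on which $\tG$ acts, preserving the vectors $\ket0$. The element $(-1)^F$ acts by the grading, the elements with $\varepsilon=-1$ act antiunitarily, and $\Gamma$ permutes the sites freely. Freeness loses nothing. A site with stabilizer $K$ embeds equivariantly in the zero- and one-particle sectors of $|K|$ freely permuted sites at the same position.

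A \emph{state} is an even, locally normal state on the quasi-local algebra of a locally finite set of sites. We extend it by $\ket0$ to all other sites. The product of the vectors $\ket 0$ is the \emph{vacuum} $\vac$. We often use the fact that a state whose restriction to a set of sites is pure is the product of that restriction and the complementary one (see \cite{AM03} for fermions).

\begin{defn}
A \emph{layer} is a collection of commuting, bounded, even, skew-adjoint operators $k_S$. They are indexed by the finite subsets $S$ of a locally finite set of sites, and vanish when $S$ has large diameter. The \emph{gates} are the unitaries $e^{k_S}$. A \emph{circuit} assigns a layer to each $q\in\mathbb Q$, almost all of them zero, and acts by applying them in order. It is \emph{invariant} if $\gamma k_{q,S}\gamma^{-1}=k_{q,\gamma S}$ for all $\gamma\in\Gamma$.
\end{defn}

A circuit is thus a list of gates, and not just an automorphism. Products and inverses are formed by concatenating and reversing lists, and $1$ is the empty list.

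\begin{defn}
An invariant state $\psi$ is \emph{invertible} if $\psi\otimes\psi'=U\vac$ for some invariant state $\psi'$ and invariant circuit $U$. Invertible states modulo invariant circuits form an abelian group $\Lat^\Gamma(\R^d)$ under stacking. The kernel of the forgetful map to $\Lat(\R^d)$ is $\SPT^\Gamma(\R^d)$.
\end{defn}

For finite $\Gamma$, it is equivalent to ask only that $\psi$ be invariant and invertible without symmetry (Proposition \ref{inverse}).

\subsection{Families of circuits}

Let $P$ be a compact polyhedron, or the product of one with $\R^m$. A \emph{field} is a function $f\colon X\to P$. It is \emph{$R$-slow} if its oscillation on every ball of radius $R$ is at most $1/R$.

\begin{defn}\label{family}
A \emph{$P$-family of size $R$} assigns a circuit $U_f$ to every $R$-slow field, subject to the following conditions.
\begin{enumerate}
\item A fixed finite set of layers is used, and the light cone of each site lies in the ball of radius $R$ about it.
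\item The generators of the gates in that light cone depend only on the restriction of $f$ to that ball. The dependence is continuous from the supremum metric to the norm topology.
\item The fields with values in a given compact set use only a locally finite set of sites.
\end{enumerate}
We identify families that agree on all sufficiently slow fields. If $\Gamma$ acts on $P$, the family is \emph{equivariant} if $U_{\gamma f}=\gamma U_f\gamma^{-1}$ gate by gate, where $(\gamma f)(x)=\gamma f(\gamma^{-1}x)$. A \emph{concordance} is a $P\times[0,1]$-family.
\end{defn}

Let $\cK(X)$ be the simplicial set whose $n$-simplices are the $\Delta^n$-families with $U_f\vac=\vac$ for all $f$. We write $\cK(X)^\Gamma$ for the invariant ones. Unless stated otherwise, families and concordances fix the vacuum, and $\sim$ denotes concordance.

Two features of this definition are used throughout. First, the equation $U_f\vac=\vac$ can be checked one site at a time, as can the commutation of gates. So families can be glued over open covers of $P$, and over overlapping regions of $X$. Second, families can be \emph{modulated}. Let $U$ be a $Q$-family, and let $\kappa\colon X\times P\to Q$ be uniformly continuous in $P$ and sufficiently slow in $X$, each uniformly in the other variable. Then $f\mapsto U_{\kappa(\cdot,f(\cdot))}$ is a $P$-family, which we write $U_\kappa$.

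\begin{lem}\label{represent}
For compact $P$, homotopy classes of maps $P\to|\cK(X)|$ correspond to concordance classes of $P$-families. The same holds relative to a subcomplex. It also holds for equivariant maps when $P$ is a free cocompact $\Gamma$-complex, and for equivariant maps from a finite free $\Gamma/\Lambda'$-complex to $|\cK(X)^{\Lambda'}|$.
\end{lem}

\begin{proof}
A family restricts to a simplicial map. Conversely, a map is homotopic to a simplicial map on a subdivision of $P$, equivariantly if the action is free. Define $\rho\colon P\to P$ by replacing each barycentric coordinate $t$ with $\max(t-\eta,0)$ and normalizing, for small $\eta>0$. Every sufficiently small set is sent by $\rho$ into one simplex. For slow $f$, we may therefore define each gate by evaluating the family of such a simplex on $\rho\circ f$. These choices agree on faces. Since $\rho$ is homotopic to the identity through maps preserving each simplex, the two constructions are mutually inverse on classes.
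\end{proof}

For a proper, coarsely Lipschitz map $j\colon X\to X'$, define $j_*U$ by moving each site at $x$ to a fresh site at $j(x)$ and evaluating on $f\circ j$. We also write $U^{(s)}$ for the result of multiplying each generator by the value of a field $s\colon X\to[0,1]$, averaged over its support.

\begin{lem}\label{moves}\hfill
\begin{enumerate}
\item For any family $W$, not necessarily fixing $\vac$, we have $WW^{-1}\sim1$ through families acting as the identity. Concordance classes form a group, and do not depend on how the layers are indexed.
\item Concordance classes do not depend on the choice of sites. If $P$ is compact and $j,j'$ are at bounded distance, then $j_*U\sim j'_*U$. This concordance is supported near the support of $j_*U$, and its size is controlled by the size of $U$ and the constants of $j,j'$.
\end{enumerate}
These statements hold equivariantly, provided in the last case that $\Gamma$ acts trivially on $P$.
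\end{lem}

\begin{proof}
For (1), use $W^{(s)}(W^{(s)})^{-1}$. To move a layer $k$ to an adjacent unused index, put $(1-s)k$ at the old index and $sk$ at the new one.

For (2), pair each site with a fresh copy. The path $e^{i\pi s(1-\mathrm{swap})/2}$ joins the identity to the graded swap and fixes $\ket0\ket0$. Conjugating all gates by these paths moves the circuit to the copies. As $\Gamma$ acts freely on sites, we may choose the paths on orbit representatives and translate them. Finally, $f\circ j$ and $f\circ j'$ are uniformly close when $f$ is slow. Embed $P$ in a Euclidean space as a neighborhood retract and interpolate linearly between them.
\end{proof}

It follows that an inclusion of stocks induces a weak equivalence on $\cK$, and we suppress changes of stock.

\subsection{The spectrum of lattice phases}

An \emph{ideal} in $X$ is a collection of subsets closed under subsets, finite unions and bounded neighborhoods. Let $\cK(\cA)\subset\cK(X)$ consist of the families whose gates lie in a member of the ideal $\cA$. Write $\langle A\rangle$ for the ideal generated by $A$, and $\cA\vee\cB$ for the ideal generated by two ideals.

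\begin{prop}[Excision]\label{excision}
The map from $\cK(\cA\cap\cB)$ to the homotopy pullback of $\cK(\cA)\to\cK(\cA\vee\cB)\leftarrow\cK(\cB)$ is a weak equivalence.
\end{prop}

\begin{proof}
A map from a compact $P$ to the homotopy pullback is a $P\times[0,1]$-family $h_s$. It is supported in some $A\cup B$, with $h_0$ supported in $A\in\cA$ and $h_1$ in $B\in\cB$. For large $L$, let $\tau(x)$ be $\frac12+(d(x,B)-d(x,A))/L$, truncated to $[0,1]$. Deform $h_s$ to $h_{(1-u)s+u\tau}$, for $u\in[0,1]$. The end $s=0$ stays supported near $A$, and the end $s=1$ stays supported near $B$. At $u=1$ we have the constant path at $h_\tau$, which is supported near both. Nothing changes over the part of $P$ where $h$ is independent of $s$.
\end{proof}

\begin{prop}[Swindle]\label{swindle}
Let $j_n\colon A\to A$, $n\ge0$, be proper and uniformly Lipschitz, with $j_0=\mathrm{id}$ and $\sup_{n,x} d(j_nx,j_{n+1}x)<\infty$. Suppose each bounded set meets only finitely many $j_n(A)$. Then $\cK(\langle A\rangle)$ is weakly contractible. If $A$ is invariant and the $j_n$ are equivariant, so is $\cK(\langle A\rangle)^\Gamma$.
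\end{prop}

\begin{proof}
Let $U$ be a compact family. By Lemma \ref{moves} we may assume it lives on $A$. The stack $\bigotimes_{n\ge0}(j_n)_*U$, on disjoint sites, is a family. Applying Lemma \ref{moves}(2) in every factor shows that it is concordant to $\bigotimes_{n\ge1}(j_n)_*U$. Cancelling gives $U\sim1$.
\end{proof}

Apply these propositions to the two halves of $X\times\R$. By Lemma \ref{moves}, $\cK(X)\to\cK(\langle X\times0\rangle)$ is a weak equivalence, so $\cK(X)\simeq\Omega\cK(X\times\R)$, naturally in the action of $\Gamma$. The same applies to ideals.

\begin{defn}
Let $E(\cA)$ be the spectrum whose $(n-1)$st space is $\cK(\cA\times\R^n)$. We write $E(X)$ when $\cA=\langle X\rangle$. The \emph{Kitaev spectrum} is $E\coloneqq E(\pt)$, regarded as a spectrum with $\Gamma$-action.
\end{defn}

By Proposition \ref{excision}, $E(-)$ takes a union of ideals to a homotopy pushout. Stacking is a natural map $E(\cA)\times E(\cA)\to E(\cA)$ restricting to the identity on each factor, so it is the addition. Any two stocks embed in their union. Hence the $\Gamma$-spectrum $E$ depends only on $\tG$ and $\varepsilon$. If $\tG=\Gamma\times\Z/2$ and $\varepsilon=1$, we may use a stock with trivial action, so the action on $E$ is trivial.

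\begin{prop}\label{sphere}
There is an equivalence $E(\R^d)\simeq S^V\wedge E$ of spectra with $\Gamma$-action. Moreover $\pi_2E=\Z$, and $\pi_qE=0$ for $q=1$ and $q>2$.
\end{prop}

\begin{proof}
Choose a geodesic triangulation of the unit sphere $S(V)$ invariant under the finite image of $\Gamma$. Let $C_\sigma$ be the cone on a simplex $\sigma$, with $C_\varnothing=\{0\}$. The group $\Gamma$ permutes the ideals $\langle C_\sigma\rangle$, and intersections of these ideals correspond to intersections of simplices. By excision, $E(\R^d)$ is the homotopy colimit of the spectra $E(\langle C_\sigma\rangle)$. For $\sigma\neq\varnothing$ these vanish, by Proposition \ref{swindle} applied to translations within $C_\sigma$. Forgetting positions is an equivariant map $E(\langle C_\varnothing\rangle)\to E$, and is an equivalence by Lemma \ref{moves}. The colimit is therefore the cofiber of $S(V)_+\wedge E\to E$, which is $S^V\wedge E$.

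For the second claim we show that $\cK(\pt)\simeq\mathrm U(1)$. A family on a point has a phase $z\colon P\to\mathrm U(1)$, defined by $U_p\ket0=z(p)\ket0$. For orthonormal even vectors $\xi,\eta$, let $r(\xi,\eta)$ be the gate with generator $\frac\pi2(\ket\eta\bra\xi-\ket\xi\bra\eta)$. It takes $\xi$ to $\eta$. Let $e$ be an even unit vector orthogonal to $\ket0$ on a fresh site. Then $r(e,z\ket0)\,r(\ket0,e)$ has phase $z$. If $z$ is null-homotopic, a scalar layer reduces us to $z=1$. In that case
\[
r(\ket0,e)^{-1}\,r(U^{(s)}\ket0,e)\,U^{(s)}
\]
fixes $\ket0$ for all $s$, and gives $U\sim1$ by Lemma \ref{moves}(1).
\end{proof}

\subsection{The comparison map}

Let $k\in\cK(\R^d\times\R)$ be an invariant circuit, with gates of diameter at most $r$. Write $y$ for the last coordinate. Let $J$ consist of the gates of the $i$th nonzero layer that lie in $\{y>ir\}$, for all $i$. Any gate from an earlier layer which overlaps a gate of $J$ is in $J$. So $k$ and $k_{J^c}k_J$ are the same automorphism, where $k_J$ is applied first. The state $k_J\vac$ is the vacuum outside a slab, and we project it to a state $\wall(k)$ on $\R^d$.

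\begin{prop}\label{walls}
The map $\wall\colon\pi_0\cK(\R^d\times\R)^\Gamma\to\Lat^\Gamma(\R^d)$ is an isomorphism. In particular $\pi_{-d}E=\Lat(\R^d)$.
\end{prop}

\begin{proof}
Let $J'\subset J$ be defined by a much higher cut. The slab circuit $k_{J\setminus J'}$ takes $k_{J'}\vac$ to $k_J\vac$, so the phase of the wall does not depend on the cut. The lower half of $k_{J\setminus J'}\vac$ is the pure state $k_J\vac$, so the wall is invertible. A concordance $k_s$ can be modulated by a slow function $s(y)$ running from $0$ to $1$. The result has the wall of $k_0$ far below and the wall of $k_1$ far above. So $\wall$ is a well-defined homomorphism.

Given $U\vac=\psi\otimes\psi'$, place copies of the sites of $\psi$ at $y=2n$ and of $\psi'$ at $y=2n+1$. Apply $U$ to all pairs $(2n,2n+1)$, then $U^{-1}$ to all pairs $(2n+1,2n+2)$. This circuit fixes $\vac$ and its wall is $\psi$, which proves surjectivity.

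For injectivity, let $k^{[s]}$ be $k$ with the generators in $J$ multiplied by $s$. The family $k^{[s]}(k_J^{(s)})^{-1}k_J$ is constant as an automorphism, and shows that $k\sim k_{J^c}k_J$. If an invariant slab circuit $W$ satisfies $Wk_J\vac=\vac$, then $k\sim(k_{J^c}W^{-1})(Wk_J)$. Both factors fix $\vac$ and are supported in half-spaces. They are trivial by Proposition \ref{swindle}.
\end{proof}

\begin{defn}
Let $\Phi$ be the composition
\[
\Lat^\Gamma(\R^d)\cong\pi_0\cK(\R^d\times\R)^\Gamma\longrightarrow\pi_0\cK(\R^d\times\R)^{h\Gamma}\cong\pi_0(S^V\wedge E)^{h\Gamma}.
\]
\end{defn}

We need a concrete description of the target. Let $\Lambda'\subset\Lambda$ be normal and of finite index in $\Gamma$, and put $G=\Gamma/\Lambda'$. Let $B_n$ be the $n$-fold join of $G$. Its points are convex combinations $\sum_it_i[g_i]_i$, and we call the indices $i$ \emph{slots}. The group $\Gamma$ acts freely and cocompactly on the $(n-2)$-connected space $\R^m\times B_n$. By Proposition \ref{sphere}, $\cK(\R^d\times\R)$ has no homotopy above degree $d+2$. Hence for $n\ge d+4$,
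\begin{equation}\label{model}
\pi_0(S^V\wedge E)^{h\Gamma}\cong\{\text{equivariant $(\R^m\times B_n)$-families in $\cK(\R^d\times\R)$}\}/{\sim}.
\end{equation}
The map $\Phi$ sends $\wall(k)$ to the constant family $k$. From now on, $M\coloneqq13^{d+1}$.

\begin{lem}\label{prepare}
Suppose the constant $B_n$-family $k$ is equivariantly concordant to $1$. Then there is an equivariant $B_n$-family of circuits $W$ on $\R^d$ with $W_f\vac=\wall(k)$ for all $f$.
\end{lem}

\begin{proof}
Modulate the concordance in the $y$ direction. This gives a $B_n$-family $k'$ equal to $k$ below some height and to $1$ above some height. Let $W=k'_J$, with the cut far down in the first region, and project to $\R^d$.
\end{proof}

\section{Point groups}\label{s_point}

\subsection{Registers}

We want the parameter in $B_M$ to be determined locally by ancillas.

\begin{defn}
A \emph{register system} on $X$ consists of the following.
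\begin{itemize}
\item A $\Gamma$-invariant graph of degree at most $\Delta$, with edges of bounded length. Its vertices, the \emph{registers}, form a locally finite $\Gamma$-set $\cV$ with positions in $X$.
\item A finite $\Gamma$-set $A$ of \emph{colors}, with $|A|>2\Delta$, such that $\Gamma$ acts freely on $\cV\times A$.
\item An equivariant map $c\mapsto f_c$, from proper colorings of the graph by $A\times\{1,2\}$ to fields $X\to B_M$. The value $f_c(x)$ depends only on the colors within a bounded distance of $x$.
\end{itemize}
The system is $R$-slow if every $f_c$ is. We call $A\times\{1\}$ and $A\times\{2\}$ the two \emph{palettes}.
\end{defn}

Since $|A|>2\Delta$, there is a unique uniform Gibbs measure $\mu$ on proper $A$-colorings \cite{SS97}, and it is invariant. Take one even qubit for each pair $(v,a)\in\cV\times A$. Encode the color $(a,1)$ at $v$ by exciting that qubit and no other qubit of $v$. Let $\Omega$ be the invariant state $\sum_c\sqrt{\mu(c)}\ket c$. Precisely, for colorings $a,b$ of a finite set $T$,
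\begin{equation}\label{omega}
\Omega(\ket a\bra b)=\int\sqrt{\mu(a\mid c|_{T^c})\,\mu(b\mid c|_{T^c})}\,d\mu(c).
\end{equation}
If the graph has no edges, $\Omega$ is a product over registers. It is then $W_0\vac$ for an invariant layer $W_0$ of real rotations.

\begin{lem}\label{free}
Let $\Gamma$ act on $\R^n$, $n\le d+1$, as in Data \ref{thedata}, and put $D=|\Gamma/\Lambda|$. Suppose each nontrivial element of $\Lambda$ moves points by more than $4DL$. Then there is a register system without edges whose fields are $(C/L)$-Lipschitz, where $C$ depends only on $d$.
\end{lem}

\begin{proof}
Choose a maximal $L$-separated subset $Z$ of $\R^n/\Gamma$. At most $13^n$ of its points lie within $6L$ of a given one. So we can assign slots in $\{1,\dots,M\}$ to the points of $Z$ such that points with equal slots are more than $6L$ apart. Normalize the functions $\max(0,2L-d(\cdot,z))$ to a partition of unity. Let $\lambda_i$ be the sum of those in slot $i$, pulled back to $\R^n$.

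A component of $\{\lambda_i>0\}$ is a union of balls of radius $2L$ about points of one orbit. It contains at most $D$ of them, since otherwise two centers within distance $4DL$ would differ by an element of $\Lambda$. Let $\cV$ be the set of all these components, each placed at the barycenter of its centers. Let $A=G$, and put
\[
f_c(x)=\sum_i\lambda_i(x)\,[c(v_i(x))]_i.
\]
Here $v_i(x)$ is the component of $\{\lambda_i>0\}$ containing $x$, and the palette is ignored. The action on $\cV\times G$ is free because $\Lambda$ acts freely on $\cV$.
\end{proof}

The hypothesis is vacuous when $\Gamma$ is finite.

\subsection{Superposition}

\begin{prop}\label{superpose}
Let $\psi$ be an invariant state and $P$ a compact $\Gamma$-polyhedron. Let $U$ be an equivariant $(P\times B_{M+2})$-family of circuits with $U_f\vac=\psi$ for all $f$. Suppose given a register system which is sufficiently slow in terms of the size of $U$. Then there is an equivariant $P$-family $\widetilde U$ with
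\[
\widetilde U_p(\Omega\otimes\vac)=\Omega\otimes\psi\qquad\text{for all slow fields }p.
\]
The construction commutes with restriction to invariant subpolyhedra of $P$, and with pullback. If the graph has no edges, $\psi=\vac$, and $U$ does not depend on $B_{M+2}$, then $W_0^{-1}\widetilde UW_0\sim U$.
\end{prop}

\begin{proof}
Write $U_c=U_{(p,f_c)}$. Everything below depends locally and continuously on $p$.

\emph{Step 1: the Berry phase.} Let $c,c'$ be proper colorings which differ at finitely many registers. After cancelling equal gates, $U_{c'}^{-1}U_c$ is a finite product of gates. It fixes the state $\vac$, so it multiplies the vacuum vector by a number $z(c,c')\in\mathrm U(1)$. We have $z(c,c')z(c',c'')=z(c,c'')$. Also $z(c,c')$ depends only on the data within a bounded distance of the registers where $c\ne c'$.

\emph{Step 2: an equivariant logarithm.} Choose $g\in G$ and replace every $f_c$ by $(1-s)f_c+s[g]_{M+1}$. This gives a continuous deformation of $z(c,c')$, which equals $1$ at $s=1$. Lifting along it defines a real number $\theta(c,c')$ with $z=e^{i\theta}$. It is additive and has the same locality as $z$.

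It does not depend on $g$. Indeed, we can move $[g]_{M+1}$ along a segment to any $[g']_{M+2}$. The lift then varies continuously in a discrete set, so it is constant. Since antiunitary elements conjugate $z$, we get
\[
\theta_{\gamma p}(\gamma c,\gamma c')=\varepsilon(\gamma)\,\theta_p(c,c').
\]

\emph{Step 3: a local potential.} Let $c$ use the first palette and $c^*$ the second. For a finite set $T\subset\cV$, let $c_T$ equal $c$ on $T$ and $c^*$ elsewhere. This coloring is proper because the palettes are disjoint. Put
\[
\theta_T(c,c^*)=\sum_{T'\subset T}(-1)^{|T\setminus T'|}\,\theta(c_{T'},c^*),\qquad \varphi_T(c)=\int\theta_T(c,c^*)\,d\mu(c^*).
\]
If $u,v\in T$ are far apart, then $\theta(c_{T'\cup\{u\}},c_{T'})$ is unaffected by whether $v\in T'$. So $\varphi_T=0$ unless $T$ has bounded diameter. The function $\varphi_T$ depends only on $c|_T$, and on $p$ near $T$.

Let $c,c'$ use the first palette and differ on a finite set, and let $T$ contain a large neighborhood of that set. By locality and M\"obius inversion,
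\[
\theta(c,c')=\theta(c_T,c'_T)=\sum_{T'\subset T}\bigl(\theta_{T'}(c,c^*)-\theta_{T'}(c',c^*)\bigr).
\]
Averaging over $c^*$ gives
\begin{equation}\label{potential}
\theta(c,c')=\sum_T\bigl(\varphi_T(c)-\varphi_T(c')\bigr).
\end{equation}
By Step 2 and the invariance of $\mu$, the diagonal operators $-i\varphi_T$ form an equivariant layer on the registers. We set them to zero on basis states that do not encode a proper coloring of $T$.

\emph{Step 4: the circuit.} Let $\widetilde U$ be this layer followed by a controlled version of $U$. A generator $k_S$ is replaced by $\sum_c\ket c\bra c\otimes k_S(p,f_c)$. The sum runs over proper first-palette colorings of a ball about $S$, large enough to determine all gates overlapping $S$. Such a coloring extends to all of $\cV$, so the new generators in each layer commute.

Let $O$ be a local observable on the original sites, and let $a,b$ be colorings of a finite set of registers. Consider the expectation of $\ket a\bra b\otimes O$ in $\widetilde U(\Omega\otimes\vac)$. It is the integral \eqref{omega} with an extra factor
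\[
e^{i\sum_T(\varphi_T(c_a)-\varphi_T(c_b))}\,\bra0U_{c_a}^{-1}OU_{c_b}\ket0,
\]
where $c_a,c_b$ are $c$ with $a,b$ inserted. The matrix element is $z(c_b,c_a)\psi(O)$. By \eqref{potential} the factor is $\psi(O)$. Thus $\widetilde U(\Omega\otimes\vac)=\Omega\otimes\psi$.

If $U$ does not depend on $B_{M+2}$, then $\theta=0$. Each $k_S$ is then merely multiplied by a diagonal projection which fixes $\Omega$. Deform these projections linearly to $1$. Then $W_0$ commutes with $U$, and we scale it away.
\end{proof}

\begin{cor}\label{strictify}
Let $y$ be an equivariant $B_{2M+4}$-family in $\cK(X)$. Suppose there is a register system without edges which is sufficiently slow in terms of the size of $y$. Then $y|_{B_{M+2}}$ is equivariantly concordant to a constant family.
\end{cor}

\begin{proof}
Write $B=B_{M+2}$, so $B_{2M+4}=B*B$. Pull $y$ back along the map $(\beta_1,u,\beta_2)\mapsto(1-u)\beta_1+u\beta_2$. Apply Proposition \ref{superpose} in the variable $\beta_2$, with $P=B\times[0,1]$ and $\psi=\vac$. Then $W_0^{-1}\widetilde UW_0$ is an equivariant concordance in $\cK(X)$. At $u=0$ it is concordant to $y|_B$. At $u=1$ it does not depend on $\beta_1$.
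\end{proof}

\subsection{Putting it together}

\begin{thm}\label{point}
If $\Gamma$ is finite, $\Phi\colon\Lat^\Gamma(\R^d)\to\pi_0(S^V\wedge E)^{h\Gamma}$ is an isomorphism.
\end{thm}

\begin{proof}
Here $m=0$, and Lemma \ref{free} provides arbitrarily slow register systems without edges. Surjectivity follows from \eqref{model} and Corollary \ref{strictify}. Suppose $\Phi(\psi)=0$. By \eqref{model} and Lemma \ref{prepare}, we may assume there is an equivariant $B_{M+2}$-family with $W_f\vac=\psi$. Proposition \ref{superpose}, with $P$ a point, gives an invariant circuit $W_0^{-1}\widetilde WW_0$ taking $\vac$ to $\psi$.
\end{proof}

The same construction shows that the theorem applies to every symmetric state which is trivial, or invertible, once the symmetry is forgotten.

\begin{prop}\label{inverse}
Let $\Gamma$ be finite. An invariant state $\psi$ which is invertible without symmetry is invertible.
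\end{prop}

\begin{proof}
Fix an invariant set $S$ of sites carrying $\psi$. Let $\cW$ be the simplicial set of families $U$ such that $U_f\vac$ restricts to $\psi$ on $S$. By hypothesis it contains a circuit $U^0$, with $U^0\vac=\psi\otimes\psi'$. A state $\phi$ on $S$ equals $\psi$ if and only if $(U^0)^{-1}(\phi\otimes\psi')=\vac$. So membership in $\cW$ is a local condition, and Lemma \ref{represent} applies.

We claim that every compact family $U$ in $\cW$ is concordant in $\cW$ to $U^0$. Let $U_1$ be $U$ stacked with a fresh copy of $U^0$. Let $U_2$ be $U^0$ stacked with a fresh copy of $U$. By purity, $U_1\vac$ and $U_2\vac$ differ by a fixed, position-preserving permutation of sites outside $S$. Append a layer implementing it to $U_2$. Scaling the added gates shows that $U_1\sim U$ and $U_2\sim U^0$ in $\cW$. Now $k=U_2^{-1}U_1$ fixes $\vac$, and $U_1\sim U_2k$. Move $k$ to fresh sites by Lemma \ref{moves}, then scale it away. This proves the claim.

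So $\cW$ is weakly contractible, and there is an equivariant $B_M$-family in $\cW$. Control it by a register system without edges, as in Step 4 above, omitting the diagonal layer. The result, applied to $W_0\vac$, is an invariant state whose restriction to $S$ is an average of copies of $\psi$. By purity it is $\psi\otimes\psi''$, with $\psi''$ invariant.
\end{proof}

\begin{rem}
Letting $\tG$ act trivially on space replaces $S^V$ by $S^d$ and leaves $E$ unchanged. So a crystalline symmetry and the corresponding internal symmetry differ on the lattice exactly by a representation sphere. If $E$, with its action, is the spectrum $F$ of Ansatz \ref{ansatz}, then Debray's FCEP \cite[\S2]{Deb21} converts this sphere into a change of internal symmetry type.
\end{rem}

\section{Crystallographic groups}\label{s_space}

\begin{thm}\label{space}
For any $\Gamma$ as in Data \ref{thedata}, $\Phi$ is surjective. If $\Phi(\psi)=\Phi(\phi)$, there are an invariant state $\Omega$ and an invariant circuit taking $\psi\otimes\Omega$ to $\phi\otimes\Omega$. Moreover, there is a continuous path of invariant finite-range Hamiltonians, with unique and uniformly gapped ground states, which joins $\Omega$ to a product state in the trivial phase.
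\end{thm}

Lemma \ref{free} no longer applies, because $\Lambda$ moves points by distances smaller than the size of a typical family. We first introduce a space in which these distances grow.

\subsection{A contractible cone}

Write $X=\R^d\times\R=\R^m\times Y$, with coordinates $(x,w)$. Let
\[
\hX=\R^m\times Y\times[1,\infty),\qquad ds^2=t^2dx^2+dw^2+dt^2.
\]
The group $\Gamma$ acts by isometries. We identify $X$ with the slice $t=1$ and call $t$ the \emph{height}. Families of bounded height on $\hX$ project to families on $X$. Let $\hX\times\N$ be a disjoint union of copies of $\hX$ at infinite distance from each other.

\begin{lem}\label{cone}
The spaces $\cK(\hX)$ and $\cK(\hX\times\N)$ are weakly contractible.
\end{lem}

\begin{proof}
Let $A_i=\{x_1=\dots=x_i=0\}$. Split $A_{i-1}$ into halves according to the sign of $x_i$. On these halves use the maps
\[
j_n\colon x_i\longmapsto x_i\pm\log(1+n/t).
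\]
We have $t\,|\partial_t\log(1+n/t)|\le1$ and $t\log\frac{t+n+1}{t+n}\le1$. So the $j_n$ are uniformly Lipschitz and consecutive ones are within distance $1$. Each bounded set meets finitely many of their images. By Proposition \ref{swindle}, $E$ vanishes on both halves. Their ideals intersect in $\langle A_i\rangle$, so $E(\langle A_{i-1}\rangle)\simeq\Sigma E(\langle A_i\rangle)$. Finally $E(\langle A_m\rangle)=0$, using the maps $t\mapsto t+n$. Thus $E(\hX)=0$. The same maps work on all copies of $\hX$ at once.
\end{proof}

\subsection{Realization}

Let $X_T$ be $X$ with the $\R^m$ directions stretched by the factor $T/2$. It has the same families as $X$, but their sizes are measured differently. In this subsection $G=\Gamma/\Lambda$ and $B=B_{2M+4}$.

\begin{lem}\label{squeeze}
Let $y$ be an equivariant $(\R^m\times B)$-family in $\cK(X)$. There is an $R$ such that, for all large $T$, $y$ is equivariantly concordant to a family of size at most $R$ on $X_T$.
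\end{lem}

\begin{proof}
By Lemmas \ref{cone} and \ref{represent}, there is an equivariant concordance $h_s$ on $\hX$ from $h_0=y$ to $h_1=1$. Let $s(t)$ equal $1$ for $t\le T$, then decrease to $0$ with a small slope depending only on $h$. The family $h_{us(t)}$, $u\in[0,1]$, has bounded height. It joins $y$ to $h_{s(t)}$. The size of $h_{s(t)}$ is bounded independently of $T$, and its gates lie above height $T$ minus a constant. Above height $T/2$, the projection $\hX\to X_T$ does not increase lengths.
\end{proof}

On $X_T$, the coordinate $x$ is an equivariant $(2/T)$-Lipschitz field with values in $\R^m$. If $T$ is large compared with the size of $y$, we can substitute it for the parameter $b\in\R^m$. This gives an equivariant $B$-family $y_x$.

\begin{lem}\label{evaluate}
If $T$ is large compared with the size of $y$ on $X_T$, then $y$ is equivariantly concordant to the pullback of $y_x$ to $\R^m\times B$.
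\end{lem}

\begin{proof}
For real $j\ge0$, let $\kappa_j(x,b)$ be the point nearest to $x$ in the closed ball of radius $j$ about $b$. Let $\sigma_j(x,b)$ be $|x-b|-j+3$, truncated to $[0,1]$. These functions are equivariant, and Lipschitz in $(x,b,j)$. Put
\[
z_j=y_{\kappa_j}^{(\sigma_j)}\bigl(y_x^{(\sigma_j)}\bigr)^{-1}.
\]
Near any site, either $\sigma_j=1$ and both factors fix the vacuum, or $\kappa_j=x$ and the factors cancel. So $z_j$ fixes $\vac$. It has no gates where $|x-b|<j-4$. Hence the stack $\bigotimes_{n\ge0}z_n$, on disjoint sites, satisfies condition (3) of Definition \ref{family}. Moving $j$ from $n$ to $n+1$ in every factor shows that this stack is concordant to $\bigotimes_{n\ge1}z_n$. Therefore $z_0=y\,y_x^{-1}$ is concordant to $1$.
\end{proof}

\begin{proof}[Proof of surjectivity in Theorem \ref{space}]
Represent a class by $y$ as in \eqref{model}. By the two lemmas, it is also represented by a $B$-family on $X_T$ whose size is bounded independently of $T$. Choose $L$ large compared with this size. Then choose $T$ so large that $\Lambda$ moves the points of $X_T$ by more than $4DL$. By Lemma \ref{free} and Corollary \ref{strictify}, the family becomes constant over $B_{M+2}$, up to concordance. By \eqref{model} the class is in the image of $\Phi$.
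\end{proof}

\subsection{Passing to a finite quotient}

\begin{lem}\label{supercell}
Let $\Lambda'\subset\Lambda$ have finite index. Every map from a compact polyhedron to $|\cK(\hX)^{\Lambda'}|$ becomes null-homotopic in $|\cK(\hX)^{N\Lambda'}|$ for large $N$.
\end{lem}

\begin{proof}
Represent the map by an invariant $P$-family $U$. Let $\lambda\in\Lambda'$ act on the $N$th component of $\hX\times\N$ as $N\lambda$. Putting a copy of $U$ on every component gives an invariant family. By Lemma \ref{cone}, its pullback to $\R^m\times P$ is equivariantly concordant to $1$. This concordance has a single size, valid on all components. On the $N$th component, substitute $x/N$ for the parameter in $\R^m$. This field is equivariant, and it is slow enough for large $N$. We obtain an $N\Lambda'$-invariant concordance from $U$ to $1$.
\end{proof}

\begin{prop}\label{finite}
Let $k\in\cK(X)^\Gamma$ satisfy $\Phi(\wall(k))=0$. Then there is a finite quotient $G=\Gamma/N\Lambda$ such that the constant $B_{M+2}$-family $k$ is equivariantly concordant to $1$ in $\cK(X)$.
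\end{prop}

\begin{proof}
We first do this on $\hX$, by induction on the number $n$ of slots. The case $n=0$ is empty. Suppose we have an equivariant homotopy $B_n\times[0,1]\to|\cK(\hX)^{\Lambda'}|$ from $k$ to $1$, where $B_n$ is formed from $\Gamma/\Lambda'$. Let $CB_n$ be the cone on $B_n$. Our homotopy, together with the constant maps at $k$ and $1$, defines a map on $B_n\times[0,1]\cup CB_n\times\{0,1\}$. By Lemma \ref{supercell}, it extends over $CB_n\times[0,1]$ after we shrink $\Lambda'$ to some $\Lambda''=N\Lambda'$.

The translates of this extension by $\Gamma/\Lambda''$ agree on $B_n\times[0,1]$. They define an equivariant homotopy over the join $B_n*(\Gamma/\Lambda'')$. Pulling back to the $(n+1)$-fold join of $\Gamma/\Lambda''$ completes the induction. So we obtain a finite quotient $G$ and an equivariant concordance $h^0$ from $k$ to $1$ over $B=B_{M+2}$, on $\hX$.

By hypothesis and \eqref{model}, there is also an equivariant concordance $h^1$ from $k$ to $1$ over $\R^m\times B$, of bounded height. By Lemma \ref{cone}, $h^0$ and $h^1$ are joined by an equivariant family $h^u$, $u\in[0,1]$, of such concordances over $\R^m\times B$.

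Take $T$ large. Modulate $u$ by a slow function of the height which is $0$ for $t\le T$ and $1$ for very large $t$. Substitute $x$ for the parameter in $\R^m$ above height $T/2$, where $x$ is slow. Below height $T$ nothing depends on that parameter, since $h^0$ does not. The result is an equivariant concordance from $k$ to $1$ over $B$. At large heights it agrees with $h^1$, which has no gates there. So it has bounded height, and we project it to $X$.
\end{proof}

The number of slots was fixed in advance, although $G$ was not. This matters in the next lemma.

\subsection{Colorings}

\begin{lem}\label{color}
For any finite quotient $G=\Gamma/N\Lambda$, there are arbitrarily slow register systems on $\R^d$ whose state $\Omega$ has the property stated in Theorem \ref{space}.
\end{lem}

\begin{proof}
Choose a free $\Gamma$-set $\cV$ with positions in $\R^d$ which are $1$-dense and uniformly locally finite. Choose an equivariant map $g\colon\cV\to G$. For large $L$, join distinct registers at distance at most $6L$. Let $A=\{1,\dots,q\}$ with trivial action, where $q$ is much larger than the degree $\Delta$.

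Given a proper coloring $c$, go through the $2q$ colors in order. Select each register of the current color which has no previously selected register within distance $L$. Give it the first slot not used by a previously selected register within distance $6L$. At most $13^d\le M$ slots are needed. Normalize the functions $\max(0,2L-|x-v|)$, for selected $v$, to a partition of unity $\lambda_v$. Put
\[
f_c(x)=\sum_v\lambda_v(x)\,[g(v)]_{\mathrm{slot}(v)}.
\]
This field is $(C/L)$-Lipschitz and equivariant in $c$. It depends on $c$ within distance $O(qL)$.

For $\beta\in[0,1]$, let $\mu_\beta$ be the Gibbs measure which gives weight $\beta$ to each monochromatic edge, so $\mu_0=\mu$. Define $\Omega_\beta$ from $\mu_\beta$ as in \eqref{omega}. For a basis state $c$ of the neighbors of $v$, let $n_c(a)$ count the neighbors which encode the color $a$. Let $\xi_v(c)$ be the unit vector proportional to $\sum_a\beta^{n_c(a)/2}\ket a$, and put
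\[
h_v(\beta)=1-\sum_c\ket c\bra c\otimes\ket{\xi_v(c)}\bra{\xi_v(c)}.
\]
These projections are continuous in $\beta$, are permuted by $\Gamma$, and annihilate $\Omega_\beta$. At $\beta=1$ each acts on a single register and has a one-dimensional kernel, so $\Omega_1$ is a trivial product state. At least $q-\Delta$ colors have $n_c(a)=0$, which gives
\[
\|h_v(\beta)-h_v(1)\|\le\sqrt{\Delta/q}.
\]

We use Yarotsky's theorem \cite{Yar04,Yar05}. It concerns a sum of on-site Hamiltonians on $\Z^d$ with nondegenerate ground states and gap at least $1$. If each term of a finite-range perturbation has norm below a constant depending only on $d$ and the range, the perturbed system has a unique ground state and a uniform gap. Group the registers into unit cubes. The range and the number of registers per cube do not depend on $q$. So for large $q$ the theorem applies to $\sum_vh_v(\beta)$ for all $\beta$, and the ground state is $\Omega_\beta$.
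\end{proof}

\begin{proof}[End of the proof of Theorem \ref{space}]
Stacking with an inverse of $\phi$, we may assume $\phi=\vac$. By Proposition \ref{finite} and Lemma \ref{prepare}, after changing $\psi$ by an invariant circuit, there is an equivariant $B_{M+2}$-family with $W_f\vac=\psi$. Choose a register system from Lemma \ref{color} which is slow enough for $W$. Proposition \ref{superpose} gives an invariant circuit taking $\Omega\otimes\vac$ to $\Omega\otimes\psi$.
\end{proof}

\section{Examples}\label{examples}

For finite $\Gamma$, Theorem \ref{point} gives
\begin{equation}\label{spt}
\SPT^\Gamma(\R^d)\cong\pi_0(S^V\wedge\tau_{>-d}E)^{h\Gamma}.
\end{equation}
This group is filtered by subquotients of $H^p(\Gamma;\pi_{p-d}E)$, with twisted coefficients and $1\le p\le d+2$. So it is annihilated by $|\Gamma|^{d+2}$, in every dimension.

\subsection{The fermionic spectrum in high degrees}

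\begin{prop}\label{low}
For fermions, there is a map $E\to\Sigma^2I_\Z$ which is an isomorphism on $\pi_q$ for $q\ge-1$.
\end{prop}

\begin{proof}
We have $\pi_0E=\Z/2$, given by parity. Also $\pi_{-1}E=\Z/2$, generated by the Kitaev chain; we recall why (compare \cite{BO21}). The half-line von Neumann algebra of an invertible chain is a graded tensor factor of a type I algebra, so it is a type I superfactor. Its type, even or odd, is an additive invariant of circuits, and is odd for the Kitaev chain. Suppose it is even. The two sides of a long interval are uncorrelated. By uniqueness of purifications, a gate on the interval and its ancillas makes the state a product across it. Doing this on a sequence of disjoint intervals leaves a product of finite pure states, which is trivial.

Since $\pi_2E=\Z$ and $\pi_1E=0$, there is a map $E\to\Sigma^2I_\Z$ which is an isomorphism on $\pi_2$. The target also has $\pi_1=0$ and $\pi_0=\pi_{-1}=\Z/2$. By naturality of $k$-invariants, it suffices to show that those of $\tau_{\ge0}E$ and $\tau_{[-1,0]}E$ are nonzero. We use \eqref{spt} for a unitary reflection with square $1$. Write $\sigma$ for the sign representation.

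Suppose $\tau_{\ge0}E$ splits. Then for $d=1$ the group \eqref{spt} is $H^1(\Z/2;\Z/2)\oplus H^3(\Z/2;\Z_\sigma)$, of order $4$. On the lattice, we can disentangle an SPT state on a half-line and on its mirror image. What remains is a finite system, classified by its parity and reflection eigenvalue. Two fermions at $\pm1$ have even parity and eigenvalue $-1$, and a symmetric circuit pumps them to infinity. So the order is at most $2$, a contradiction.

Suppose $\tau_{[-1,0]}E$ splits. For $d=2$ the group \eqref{spt} is the $\tau_{\ge-1}E$-cohomology in degree $1$ of the Thom spectrum $(B\Z/2)^{-\sigma}=\R P_{-1}^\infty$. Consider the classes $x^0\in H^0(-;\pi_{-1}E)$ and $x^1\in H^1(-;\pi_0E)$. The first is pulled back along $\R P_{-1}^\infty\to\R P^\infty_+\to S^0$, so it survives. The second is a cycle since $\mathrm{Sq}^2x^1=0$, and only the $k$-invariant that we assumed to vanish could hit it. So the order is at least $4$.

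On the lattice, every SPT state can be disentangled away from the mirror. By Proposition \ref{inverse}, the group is then a quotient of the group of chains with internal $\Z/2$ symmetry. The latter has order at most $4$, by Theorem \ref{point}. Two Kitaev chains exchanged by $\Z/2$ are nontrivial in it, because the exchange acts on the half-line factor by an odd unitary. But they are trivial in the plane, since they can be pumped to infinity on opposite sides of the mirror. So the order is at most $2$, a contradiction.
\end{proof}

Let $\cP=\Lat(\R^2)$ be the group of two-dimensional invertible fermionic phases. On $\pi_{-2}$, the map of Proposition \ref{low} is a homomorphism $\nu\colon\cP\to\Z/24$. The spectrum $\tau_{\ge-2}E$ is the pullback of $\tau_{\ge-2}\Sigma^2I_\Z$ along $\nu$, so it is determined by the pair $(\cP,\nu)$. With infinite-dimensional sites, one expects that $\cP\cong\Z$ and that $\nu$ is onto, with generator the chiral Majorana state of \cite{JST26}.

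\subsection{Spinless fermions with a point group symmetry}

\begin{cor}\label{tables}
Let $\Gamma$ be finite, $\tG=\Gamma\times\Z/2$ and $\varepsilon=1$. Let $F=\Sigma^2I_\Z\MTSpin$.
\begin{enumerate}
\item For $d\le2$, $\SPT^\Gamma(\R^d)$ is the kernel of the forgetful map $\pi_0(S^V\wedge F)^{h\Gamma}\to\pi_{-d}F$.
\item For $d=3$, $\SPT^\Gamma(\R^3)$ is determined by $(\cP,\nu)$ and the representation $V$. If $\cP\cong\Z$ and $\nu$ is onto, it is isomorphic to $\pi_0(S^V\wedge F)^{h\Gamma}$.
\end{enumerate}
\end{cor}

\begin{proof}
The action on $E$ is trivial. The map $F\to\Sigma^2I_\Z$ dual to the unit of $\MTSpin$ is an isomorphism on $\pi_q$ for $q\ge-1$. So $\tau_{\ge-1}E\simeq\tau_{\ge-1}F$, and (1) follows from \eqref{spt}.

On $\pi_{-2}$ that map is a surjection $\Z\to\Z/24$, dual to the real $e$-invariant. Under the hypothesis of (2), it differs from $\nu$ by multiplication by an integer $u$, which we may choose prime to $6|\Gamma|$. We obtain a map $\tau_{\ge-2}E\to\tau_{\ge-2}F$ which is an equivalence after inverting $u$. The groups \eqref{spt} for both spectra are annihilated by a power of $|\Gamma|$, so they agree. Finally $\pi_{-3}F=0$.
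\end{proof}

Debray's FCEP identifies the right-hand sides with groups of invertible field theories with a spin-$1/2$ internal symmetry, and computes them \cite[\S\S4--5]{Deb21}. Table \ref{table} lists what this gives for lattice systems in the plane. In dimension $3$, under the hypothesis of (2), one gets for example $\Z/16$ for a reflection, $0$ for chiral tetrahedral symmetry, and $(\Z/2)^{\oplus5}$ for full octahedral symmetry.

\begin{table}[h]
\begin{tabular}{lccc}
\toprule
 & $n$ odd & $n\equiv2\bmod4$ & $n\equiv0\bmod4$\\
\midrule
Rotations $C_n$ & $\Z/n$ & $\Z/(n/2)$ & $\Z/(n/2)$\\
Rotations and reflections $D_{2n}$ & $\Z/2$ & $\Z/2$ & $(\Z/2)^{\oplus2}$\\
\bottomrule
\end{tabular}
\medskip
\caption{The groups $\SPT^\Gamma(\R^2)$ for spinless fermions. These are unconditional.}\label{table}
\end{table}

For a wallpaper group with spinless fermions, Theorem \ref{space} shows in the same way that every class in $\pi_0(S^V\wedge\tau_{\ge-1}F)^{h\Gamma}$ is realized by an SPT state, and that the class determines the gapped phase.

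\subsection{Glide symmetry}

Let $\tG=\Z\times\widetilde K$, where $\Z$ is generated by a unitary glide reflection of $\R^d$ and $\widetilde K$ is any finite internal symmetry, with quotient $K$ by fermion parity. A \emph{glide SPT state} is an invertible state whose class in $\Lat^K(\R^d)$ vanishes. Lu-Shi-Lu \cite{LSL17} conjectured the following classification, which Debray \cite[\S6]{Deb21} deduced from Ansatz \ref{ansatz}.

\begin{cor}\label{glide}
The invariant $\Phi$ maps glide SPT states onto $\Lat^K(\R^{d-1})\otimes\Z/2$. Two such states with the same invariant lie in the same gapped phase.
\end{cor}

\begin{proof}
We may choose the stock defining $E$ so that $\Z$ acts trivially on it. The target of $\Phi$ is then $\pi_0(S^V\wedge E^{hK})^{h\Z}$, and the generator of $\Z$ acts by $-1$ on homotopy groups. The kernel of the map forgetting $\Z$ is therefore $\pi_1(S^d\wedge E^{hK})\otimes\Z/2$. Now apply Theorem \ref{point} to $K$ and Theorem \ref{space} to $\Gamma$.
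\end{proof}

\subsection{Comparison with prior work}\label{prior}

That invertible phases should form a spectrum, and that symmetric phases should be its equivariant cohomology, is due to Kitaev \cite{Kit13}; see also \cite{Xio18,GJF19}. Spectra of invertible states or quantum cellular automata have been constructed in \cite{Kub25,CGT25,JY26,Lud26,JST26}. We claim no novelty for the existence of $E$, and we have not compared our model with these. Proposition \ref{walls} uses Kitaev's pump.

The closest earlier result is Kubota's \cite{Kub25}. Working with almost local Hamiltonians, he builds an equivariant homology theory of localized crystalline phases, and shows that it is a direct summand of the group of all crystalline phases. For finite internal symmetry he defines a map to the Borel theory, and shows that it is an isomorphism in dimension $1$. Theorems \ref{point} and \ref{space} compare all crystalline phases with the Borel theory, in every dimension. They do so for states with a finite-depth inverse, and so do not formally imply the corresponding statements in his model.

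Superposing group-valued spins is the idea behind the group cohomology and decorated domain wall states \cite{CGLW13,CLV14}. Slowly varying parameters appear as physical arguments in \cite{Kit13,TE18}. Our treatment of families follows the sheaf-theoretic methods of Gromov \cite{Gro86} and Madsen-Weiss \cite{MW07}. The cone and the comparison with homotopy fixed points come from controlled algebra \cite{CP95}, and passing to large finite quotients is an idea of Farrell-Hsiang \cite{FaH78}. The greedy procedure in Lemma \ref{color} is standard in distributed computing \cite{Lin92}.

\section{Conclusion and outlook}\label{outlook}

\subsection{The coefficient spectrum}
For the states considered here, what is left of Ansatz \ref{ansatz} is to identify $E$, with its action of fermion parity and time reversal. The FCEP would already follow from a weaker statement: that twisting $E$ by a representation sphere is the same as twisting these two actions. This is a form of emergent Lorentz invariance. We expect a proof to use unitarity in an essential way, as Sopenko \cite{Sop25} does for bosons in dimension $2$.

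\subsection{The ancillary state}
We do not know whether $\Omega$ can be omitted from Theorem \ref{space}, or whether $\Phi$ is constant along all gapped paths. Our method cannot simply replace $\Omega$ by a state prepared with a symmetric circuit, since translation-invariant quantum circuits of bounded depth cannot properly color cycles with certainty \cite{CFG26}. A nonzero kernel of $\Phi$ would resemble the Nil groups of algebraic $K$-theory.

\subsection{Other symmetry types}
The spectrum $E$ is insensitive to the spatial action, so one expects the same formula with a compact Lie group of internal symmetries. This would include Altland-Zirnbauer class A. It would require registers with a continuum of colors.

\begin{thebibliography}{CGLW13}

\bibitem[AM03]{AM03} H.~Araki and H.~Moriya, \emph{Joint extension of states of subsystems for a CAR system}, Comm. Math. Phys. 237 (2003).

\bibitem[BO21]{BO21} C.~Bourne and Y.~Ogata, \emph{The classification of symmetry protected topological phases of one-dimensional fermion systems}, Forum Math. Sigma 9 (2021).

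\bibitem[CFG+26]{CFG26} X.~Coiteux-Roy, M.~Flin, C.~de Gois, M.-O.~Renou, J.~Suomela and I.~Veeren, \emph{Distributed quantum algorithms cannot color cycles with probability 1}, arXiv:2608.11720.

\bibitem[CGLW13]{CGLW13} X.~Chen, Z.-C.~Gu, Z.-X.~Liu and X.-G.~Wen, \emph{Symmetry protected topological orders and the group cohomology of their symmetry group}, Phys. Rev. B 87 (2013).

\bibitem[CGT25]{CGT25} A.~Czajka, R.~Geiko and R.~Thorngren, \emph{Anomalies on the lattice, homotopy of quantum cellular automata, and a spectrum of invertible states}, arXiv:2512.02105.

\bibitem[CGW10]{CGW10} X.~Chen, Z.-C.~Gu and X.-G.~Wen, \emph{Local unitary transformation, long-range quantum entanglement, wave function renormalization, and topological order}, Phys. Rev. B 82 (2010).

\bibitem[CLV14]{CLV14} X.~Chen, Y.-M.~Lu and A.~Vishwanath, \emph{Symmetry-protected topological phases from decorated domain walls}, Nat. Commun. 5 (2014).

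\bibitem[CP95]{CP95} G.~Carlsson and E.~K.~Pedersen, \emph{Controlled algebra and the Novikov conjectures for $K$- and $L$-theory}, Topology 34 (1995).

\bibitem[Deb21]{Deb21} A.~Debray, \emph{Invertible phases for mixed spatial symmetries and the fermionic crystalline equivalence principle}, arXiv:2102.02941.

\bibitem[ET19]{ET19} D.~V.~Else and R.~Thorngren, \emph{Crystalline topological phases as defect networks}, Phys. Rev. B 99 (2019).

\bibitem[FaH78]{FaH78} F.~T.~Farrell and W.-C.~Hsiang, \emph{The topological-Euclidean space form problem}, Invent. Math. 45 (1978).

\bibitem[FH20]{FH20} D.~S.~Freed and M.~J.~Hopkins, \emph{Invertible phases of matter with spatial symmetry}, Adv. Theor. Math. Phys. 24 (2020).

\bibitem[FH21]{FH21} D.~S.~Freed and M.~J.~Hopkins, \emph{Reflection positivity and invertible topological phases}, Geom. Topol. 25 (2021).

\bibitem[GJF19]{GJF19} D.~Gaiotto and T.~Johnson-Freyd, \emph{Symmetry protected topological phases and generalized cohomology}, J. High Energy Phys. (2019).

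\bibitem[Gro86]{Gro86} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[JST26]{JST26} C.~Jones, N.~Sopenko and R.~Thorngren, \emph{Quantum cellular automata and invertible phases of matter}, arXiv:2608.26456.

\bibitem[JY26]{JY26} M.~Ji and B.~Yang, \emph{Quantum cellular automata: the group, the space, and the spectrum}, arXiv:2602.16572.

\bibitem[Kit13]{Kit13} A.~Kitaev, \emph{On the classification of short-range entangled states}, talk at the Simons Center, 2013.

\bibitem[Kub25]{Kub25} Y.~Kubota, \emph{Stable homotopy theory of invertible gapped quantum spin systems I: Kitaev's $\Omega$-spectrum}, arXiv:2503.12618.

\bibitem[Lin92]{Lin92} N.~Linial, \emph{Locality in distributed graph algorithms}, SIAM J. Comput. 21 (1992).

\bibitem[LSL17]{LSL17} F.~Lu, B.~Shi and Y.-M.~Lu, \emph{Classification and surface anomaly of glide symmetry protected topological phases in three dimensions}, New J. Phys. 19 (2017).

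\bibitem[Lud26]{Lud26} M.~Ludewig, \emph{Quantum cellular automata are a coarse homology theory}, arXiv:2603.10501.

\bibitem[MW07]{MW07} I.~Madsen and M.~Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007).

\bibitem[SAC26]{SAC26} D.~Sheinbaum and O.~Antol\'in Camarena, \emph{Free to interacting map for crystalline SPT phases: equivariance vs crystalline equivalence}, arXiv:2607.28811.

\bibitem[SHFH17]{SHFH17} H.~Song, S.-J.~Huang, L.~Fu and M.~Hermele, \emph{Topological phases protected by point group symmetry}, Phys. Rev. X 7 (2017).

\bibitem[Sop25]{Sop25} N.~Sopenko, \emph{Reflection positivity and a refined index for 2d invertible phases}, arXiv:2509.01711.

\bibitem[SS97]{SS97} J.~Salas and A.~D.~Sokal, \emph{Absence of phase transition for antiferromagnetic Potts models via the Dobrushin uniqueness theorem}, J. Stat. Phys. 86 (1997).

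\bibitem[SXG23]{SXG23} K.~Shiozaki, C.~Z.~Xiong and K.~Gomi, \emph{Generalized homology and Atiyah-Hirzebruch spectral sequence in crystalline symmetry protected topological phenomena}, Prog. Theor. Exp. Phys. (2023).

\bibitem[TE18]{TE18} R.~Thorngren and D.~V.~Else, \emph{Gauging spatial symmetries and the classification of topological crystalline phases}, Phys. Rev. X 8 (2018).

\bibitem[Xio18]{Xio18} C.~Z.~Xiong, \emph{Minimalist approach to the classification of symmetry protected topological phases}, J. Phys. A 51 (2018).

\bibitem[Yar04]{Yar04} D.~A.~Yarotsky, \emph{Perturbations of ground states in weakly interacting quantum spin systems}, J. Math. Phys. 45 (2004).

\bibitem[Yar05]{Yar05} D.~A.~Yarotsky, \emph{Uniqueness of the ground state in weak perturbations of non-interacting gapped quantum lattice systems}, J. Stat. Phys. 118 (2005).

\end{thebibliography}

\end{document}
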